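# The CAR algebra and the $L_p$-spaces of the hyperfinite type II factors are primary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the following Banach spaces are primary: every separable nuclear C\*-algebra that is not of type I; the spaces $L_p(M)$, $1\le p<\infty$, for the hyperfinite factors of types $\mathrm{II}_1$ and $\mathrm{II}_\infty$; and the preduals of the hyperfinite factors of type $\mathrm{III}_\lambda$, $0<\lambda\le1$. The proof is a noncommutative version of the random stabilization method of Lechner, Motakis, Müller and Schlumprecht.

## 1. Introduction

A Banach space $Z$ is *primary* if, whenever $Z=E\oplus F$, one of $E,F$ is isomorphic to $Z$. It has the *uniform primary factorization property* (UPFP) if, for every operator $T$ on $Z$, the identity factors through $T$ or $\mathrm{Id}-T$ with a bound independent of $T$. The problem of deciding which classical spaces are primary goes back to Lindenstrauss [L].

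**Known results.** The space $C[0,1]$ is primary by Lindenstrauss and Pełczyński [LP], and $L_p[0,1]$ is primary by Enflo [Ma]. Lechner, Motakis, Müller and Schlumprecht [LMMS] settled $L_1(L_p)$, and $L_p(L_1)$ was recently treated in [AA].

On the noncommutative side, Arazy [Ar] proved that the Schatten classes are primary. Arias [As] treated the compact operators and nest algebras, and Blower [B] treated $B(\ell_2)$. These are all type I objects. See [AK] for a 2026 catalogue of primary spaces.

The noncommutative counterparts of $C[0,1]$ and $L_p[0,1]$ are the CAR algebra $\mathcal A=\bigotimes_{\mathbb N}M_2$ and the spaces $L_p(R)$, where $R$ is the hyperfinite $\mathrm{II}_1$ factor. To my knowledge, their primariness has been open (for $p\neq2$), as has that of the other spaces below. By [HRS] and [HS], for $p\ne2$ the hyperfinite factors of types I, $\mathrm{II}_1$, $\mathrm{II}_\infty$ and III give mutually non-isomorphic $L_p$-spaces.

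**New results.** Scalars are complex, and factors have separable preduals. We write $R_\lambda$ for the Powers factor of type $\mathrm{III}_\lambda$.

**Theorem A.** *Let $Z$ be one of the following spaces:*

1. *$\mathcal A$, or $L_p(R)$ with $1\le p<\infty$;*
2. *$L_p(B(\ell_2)\bar\otimes R)$ with $1\le p<\infty$;*
3. *$(R_\lambda)_*$ with $0<\lambda<1$.*

*There is a constant $C$ such that, for every bounded operator $T$ on $Z$ and every $\varepsilon>0$, there are operators $U,V$ on $Z$ and a scalar $\xi$ with*
$$VU=\mathrm{Id},\qquad \|U\|\|V\|\le C,\qquad \|VTU-\xi\,\mathrm{Id}\|\le\varepsilon .$$
*One can take $C=1$, except possibly in (2) with $p>1$. For $Z=\mathcal A$, the maps $U,V$ are complete contractions and the last estimate holds in the completely bounded (cb) norm, although $T$ is only assumed bounded.*

**Theorem B.** *The following spaces are primary and have the UPFP. The algebra of bounded operators on each of them has a unique maximal ideal.*

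1. *Every separable nuclear C\*-algebra that is not of type I.*
2. *$L_p(M)$, $1\le p<\infty$, for the hyperfinite factors $M$ of types $\mathrm{II}_1$ and $\mathrm{II}_\infty$.*
3. *The predual of the hyperfinite factor of type $\mathrm{III}_\lambda$, $0<\lambda\le1$.*

*The algebras in (1) are also primary as operator spaces.*

Class (1) includes the UHF algebras, the Cuntz algebras and the irrational rotation algebras. Together with Arazy's theorem, Theorem B shows that the predual of every infinite-dimensional hyperfinite factor not of type $\mathrm{III}_0$ is primary. We do not decide type $\mathrm{III}_0$, or type III with $1<p<\infty$, $p\ne2$.

**Method.** The key idea comes from [LMMS, Propositions 5.2 and 6.2]. One first takes limits of averages of diagonal entries of the operator. One then makes each refinement at random, so that by concentration all the new pieces inherit the old limiting average. Finally one sums the errors telescopically, which needs no unconditionality.

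We replace the random signs of [LMMS] by Haar-distributed unitaries. Selecting elements of the Pauli basis, the analogue of the Walsh system, would not suffice. Indeed, transposition is diagonal in that basis. It is never scalar on the traceless part of a copy of $M_4$ spanned by Pauli tensors, because such a copy contains both commuting and anticommuting pairs.

The idea of building a subfactor from successively chosen commuting matrix algebras is familiar from Popa's work [Po].

## 2. Quoted results

**(Q1) Concentration** ([GM]; in this form [MM, Corollary 17]). Give the block-diagonal group $U(d_1)\times\dots\times U(d_k)$ its Haar probability measure. If $F$ is $L$-Lipschitz for the unnormalized Hilbert–Schmidt norm, then
$$\mathbb E|F-\mathbb EF|\le C_0L(\min_j d_j)^{-1/2},$$
with $C_0$ absolute. In particular, this holds if $F$ is $L$-Lipschitz for the operator norm.

**(Q2)** For $1<p<\infty$, block triangular projections on the Schatten class $S_p$ have norm bounded in terms of $p$ only [GK].

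**(Q3)** Every bounded Schur multiplier of the trace class has entries $(f_i\mid g_j)$, where $(f_i)$ and $(g_j)$ are bounded sequences in a Hilbert space (Grothendieck; see [Pi, Theorem 5.1]).

**(Q4) Decomposition method** [Pe]. Suppose $W\simeq\ell_p(W)$ or $W\simeq c_0(W)$, and each of $W,E$ is isomorphic to a complemented subspace of the other. Then $E\simeq W$. The same proof works for operator spaces and cb maps.

**(Q5)** Every separable nuclear C\*-algebra not of type I is completely isomorphic to $\mathcal A$ [K]. The preduals of the hyperfinite factors of type $\mathrm{III}_\lambda$, $0<\lambda\le1$, are mutually isomorphic [HRS, Theorem 7.2].

Throughout, $\mathcal U$ is a fixed free ultrafilter on $\mathbb N$.

## 3. One step of stabilization

For a finite interval $I\subset\mathbb N$, let $A_I=\bigotimes_{i\in I}M_2$. Put $A_n=A_{[1,n]}$, $A_0=\mathbb C$ and $A=\bigcup_nA_n$, with normalized trace $\tau$. Fix $1\le p\le\infty$ and let $X$ be the completion of $A$ in the $L_p(\tau)$-norm. Thus $X=L_p(R)$ for $p<\infty$, and $X=\mathcal A$ for $p=\infty$.

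For $x\in X$ and $y\in A$, write $\langle x,y\rangle=\tau(y^*x)$. Let $E_n:X\to A_n$ be the trace-preserving conditional expectation. For a unitary $u\in A$ and an operator $T$ on $X$, put
$$\mathrm{Ad}\,u(x)=uxu^*,\qquad T^u=\mathrm{Ad}\,u^*\circ T\circ\mathrm{Ad}\,u .$$
Then $(T^u)^v=T^{uv}$. Let $W_I$ be the set of tensor products of Pauli matrices in $A_I$. It is an orthonormal basis of unitaries containing $1$.

An operator is *local of level $n$* if it has the form $K\otimes\mathrm{Id}$ with $K$ linear on $A_n$. Such an operator $G$ commutes with $E_m$ for $m\ge n$, and it has a unique expression
$$Gx=\sum_{v,w\in W_{[1,n]}}c_{vw}\,vxw .$$
The norm $|G|=\sum|c_{vw}|$ dominates its operator norm and its cb norm.

### Limiting averages

For a sesquilinear form $\gamma$ on $A_N$, put
$$\|\gamma\|=\sup\{|\gamma(x,y)|:\|x\|_\infty,\|y\|_\infty\le1\},\qquad \gamma^u(x,y)=\gamma(uxu^*,uyu^*).$$
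For $n\le N$, define a form on $A_n$ by
$$(\mathsf t_n\gamma)(x,y)=4^{-(N-n)}\sum_{w\in W_{(n,N]}}\gamma(xw,yw).$$
The maps $\mathsf t_n$ are contractive, and $\mathsf t_n\mathsf t_m=\mathsf t_n$ for $n\le m$. Moreover $\mathsf t_n(\gamma^u)=(\mathsf t_n\gamma)^u$ when $u\in A_n$.

A *system* is a bounded sequence $\kappa=(\kappa_n)_{n\ge0}$ of forms on the algebras $A_n$ such that $\mathsf t_n\kappa_N=\kappa_n$ for $n\le N$. Pointwise ultrafilter limits of uniformly bounded systems are systems. Unitaries act on systems, continuously for pointwise convergence, by
$$(\kappa^u)_n=\mathsf t_n\big((\kappa_N)^u\big)\qquad(N\ge n,\ u\in A_N).$$
Let $\mathcal K_n(\kappa)$ be the local operator of level $n$ satisfying $\langle\mathcal K_n(\kappa)x,y\rangle=\kappa_n(x,y)$ for $x,y\in A_n$.

An operator $T$ on $X$ gives forms $\beta_{T,N}(x,y)=\langle Tx,y\rangle$ on $A_N$, of norm at most $\|T\|$. It therefore gives a system
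$$\kappa(T)_n=\lim_{N\to\mathcal U}\mathsf t_n\beta_{T,N},$$
and $\kappa(T^u)=\kappa(T)^u$. Write $\mathcal K_n(T)=\mathcal K_n(\kappa(T))$. The *$n$-th model* of $T$ is
$$\mathcal M_n(T)=E_nTE_n+\mathcal K_n(T)(\mathrm{Id}-E_n).\tag{1}$$

**Lemma 1.** *Let $1\le n<N$, let $\gamma$ be a form on $A_N$, and put $d=2^{N-n+1}$. Let $u$ be a Haar-distributed unitary in $A_{[n,N]}$. For $x,y\in W_{[1,n-1]}$ and $b,b'\in W_{\{n\}}$,*
$$\mathbb E\big|(\mathsf t_n\gamma^u)(xb,yb')-\delta_{bb'}(\mathsf t_{n-1}\gamma)(x,y)\big|\le C_1\|\gamma\|d^{-1/2},$$
*with $C_1$ absolute. If $(b,b')\ne(1,1)$, the same holds with $\gamma^u$ in place of $\mathsf t_n\gamma^u$.*

*Proof.* The form $g(v,v')=\mathbb E\,\gamma(xuvu^*,yuv'u^*)$ on $A_{[n,N]}=M_d$ is invariant under unitary conjugation. The scalars and the traceless matrices are inequivalent irreducible representations. By Schur's lemma, $g(w,w')=0$ for distinct $w,w'\in W_{[n,N]}$, and $g(w,w)$ has a common value $\eta$ for $w\ne1$.

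The trace of a form does not depend on the orthonormal basis. Hence
$$(\mathsf t_{n-1}\gamma)(x,y)=d^{-2}\big(g(1,1)+(d^2-1)\eta\big),$$
which is within $2\|\gamma\|/d^2$ of $\eta$.

If $(b,b')\ne(1,1)$, the mean of $\gamma^u(xb,yb')$ is $\delta_{bb'}\eta$. For all $b,b'$, the mean of $(\mathsf t_n\gamma^u)(xb,yb')$ is the average of $g(bw,b'w)$ over $w\in W_{(n,N]}$. This is within $8\|\gamma\|/d^2$ of $\delta_{bb'}\eta$.

Both functions of $u$ are $4\|\gamma\|$-Lipschitz in operator norm, so (Q1) finishes the proof. ∎

**Lemma 2.** *Let $n\ge1$ and $\delta>0$. Given finitely many systems $\kappa$ and finitely many operators $T$, there are $N>n$ and a unitary $u\in A_{[n,N]}$ such that, for all of them,*
$$|\mathcal K_n(\kappa^u)-\mathcal K_{n-1}(\kappa)|\le\delta,\qquad \|\mathcal M_n(T^u)-\mathcal M_{n-1}(T)\|\le\delta .$$
*For $p=\infty$, the second norm may be taken to be the cb norm.*

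*Proof.* Add the systems $\kappa(T)$ to the list, and take $u$ at random. Apply Lemma 1 to $\gamma=\kappa_N$. It shows that each matrix entry on $A_n$ of $\mathcal K_n(\kappa^u)-\mathcal K_{n-1}(\kappa)$ tends to zero in mean as $N\to\infty$.

Next, we have
$$\mathcal M_n(T^u)-\mathcal M_{n-1}(T)=H+\big(\mathcal K_n(T^u)-\mathcal K_{n-1}(T)\big)(\mathrm{Id}-E_n),\tag{2}$$
where
$$H=E_nT^uE_n-E_{n-1}TE_{n-1}-\mathcal K_{n-1}(T)(E_n-E_{n-1}).$$
Note that $H=E_nHE_n$. The entry $\langle H(xb),yb'\rangle$ vanishes when $b=b'=1$, because $u$ commutes with $A_{n-1}$. Otherwise it equals
$$\beta_{T,N}^u(xb,yb')-\delta_{bb'}\kappa(T)_{n-1}(x,y).$$
By Lemma 1, this tends to zero in mean as $N\to\mathcal U$.

All these operators lie in finite-dimensional spaces of cb maps that depend only on $n$. So the sum of the expected norms of the errors tends to zero along $\mathcal U$, and a suitable $u$ exists. ∎

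## 4. Iteration and proof of Theorem A(1)

Fix a summable sequence $\delta_n>0$ and a dense sequence $(g_k)$ in $X$. Define rank-one operators $F_kx=\langle x,1\rangle g_k$.

Consider unitaries $u_n\in A_{[n,N_n]}$, and put $v_0=1$ and $v_n=u_1\cdots u_n$. We say that they *stabilize $T$ from step $m$* if
$$\|\mathcal M_n(T^{v_n})-\mathcal M_{n-1}(T^{v_{n-1}})\|\le\delta_n\qquad(n\ge m).$$

**Lemma 3.** *Suppose each $F_k$ is stabilized from step $k$. Then the strong limits*
$$J=\lim_n\mathrm{Ad}\,v_n,\qquad Q=\lim_nE_n\,\mathrm{Ad}\,v_n^*$$
*exist, are contractions, and satisfy $QJ=\mathrm{Id}$. If $T$ is stabilized from step $m$, then*
$$\|QTJ-\mathcal M_{m-1}(T^{v_{m-1}})\|\le\sum_{n\ge m}\delta_n .\tag{3}$$

*Proof.* If $x\in A_l$, then $\mathrm{Ad}\,v_n(x)$ is constant for $n\ge l$. Hence $J$ exists. The sequence
$$E_n\mathrm{Ad}\,v_n^*(g_k)=\mathcal M_n(F_k^{v_n})1$$
is Cauchy for each $k$. Hence $Q$ exists.

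For $x\in A_l$ and $n\ge l$, we have $E_n\mathrm{Ad}\,v_n^*Jx=x$ and
$$\mathcal M_n(T^{v_n})x=E_n\mathrm{Ad}\,v_n^*\,TJx\longrightarrow QTJx .$$
Thus $QJ=\mathrm{Id}$, and the norm-Cauchy sequence $\mathcal M_n(T^{v_n})$ has limit $QTJ$. Summing its increments gives (3). ∎

*Proof of Theorem A(1).* Take $\sum\delta_n\le\varepsilon$. Choose $u_n$ by applying Lemma 2 to $T^{v_{n-1}},F_1^{v_{n-1}},\dots,F_n^{v_{n-1}}$. By Lemma 3, $QTJ$ is within $\varepsilon$ of
$$\mathcal M_0(T)=\langle T1,1\rangle E_0+\xi(\mathrm{Id}-E_0),\qquad \xi=\kappa(T)_0(1,1).$$
Let $z=\mathrm{diag}(1,-1)$, and identify $A$ with $M_2\otimes A$ by shifting the tensor factors. The contractions
$$J_0x=z\otimes x,\qquad Q_0(b\otimes x)=\tau(zb)x$$
satisfy $Q_0J_0=\mathrm{Id}$ and $E_0J_0=0$. Take $U=JJ_0$ and $V=Q_0Q$.

For $p=\infty$ these maps are complete contractions, and Lemma 2 lets us carry out the telescoping in the cb norm. ∎

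## 5. Proof of Theorem A(2)

Let $p<\infty$, $X=L_p(R)$ and $Y=L_p(B(\ell_2)\bar\otimes R)$. Finite matrices over $A$ are dense in $Y$. On such matrices, let $P_+$ keep the entries $(i,j)$ with $i\le j$, and let $P_-=\mathrm{Id}-P_+$.

Let $T$ be an operator on $Y$. For $\alpha=(a,b,c,d)\in\mathbb N^4$, let $T_\alpha x$ be the $(c,d)$ entry of $T(e_{ab}\otimes x)$. Fix $\delta_n>0$ with $\Delta=\sum n^5\delta_n$ as small as we please.

**Step 1: simultaneous stabilization.** We choose integers $s_1<s_2<\cdots$ alternately with the unitaries $u_n$. Write $s(\alpha)=(s_a,s_b,s_c,s_d)$. Once $s_1,\dots,s_n$ are known, define systems
$$\kappa^{\alpha,n}=\lim_{s_{n+1}\to\mathcal U}\cdots\lim_{s_m\to\mathcal U}\kappa(T_{s(\alpha)}),\qquad m=\max\alpha .$$
No limits are taken if $m\le n$.

The *$n$-type* of $\alpha$ records the positions and values of its entries that are at most $n$, and the order and equality relations among its other entries. There are finitely many $n$-types, and $\kappa^{\alpha,n}$ depends only on the $n$-type. Put
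$$G_n^\alpha=\mathcal K_n\big((\kappa^{\alpha,n})^{v_n}\big).$$

Since $\kappa^{\alpha,n-1}=\lim_{s_n\to\mathcal U}\kappa^{\alpha,n}$, at step $n$ we can choose $s_n>s_{n-1}$ such that
$$\big|\mathcal K_{n-1}\big((\kappa^{\alpha,n})^{v_{n-1}}\big)-G_{n-1}^\alpha\big|\le\delta_n\quad\text{for all }\alpha .$$
Then choose $u_n$ by Lemma 2 with $\delta=\delta_n$. We apply it to the $v_{n-1}$-conjugates of the systems $\kappa^{\alpha,n}$, of the operators $T_{s(\alpha)}$ with $\max\alpha\le n$, and of $F_1,\dots,F_n$.

Put $D_0^\alpha=G_0^\alpha$ and $D_n^\alpha=G_n^\alpha-G_{n-1}^\alpha$. The operator $D_n^\alpha$ is local of level $n$ and depends only on the $n$-type of $\alpha$. For $n\ge1$ we have $|D_n^\alpha|\le2\delta_n$. Let $G^\alpha=\sum_{n\ge0}D_n^\alpha$.

Let $J,Q$ be given by Lemma 3, and let $m=\max\alpha$. By (3), $QT_{s(\alpha)}J$ is within $\sum_{n\ge m}\delta_n$ of an operator of the form
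$$E_{m-1}T'E_{m-1}+G'(\mathrm{Id}-E_{m-1}),\tag{4}$$
where $G'$ is local of level $m-1$ and $\|G'-G^\alpha\|\le2\sum_{n\ge m}\delta_n$.

**Step 2: marking rows and columns.** Let $z_k$ be the copy of $z$ in tensor position $k$. Let $\iota:X\to X$ move the $k$-th tensor factor to position $3k-1$. Let $\iota^\dagger$ be its left inverse, obtained by applying $\tau$ in all other positions. Put
$$J_{ab}x=z_a\iota(x)z_b,\qquad J_{cd}^\dagger x=\iota^\dagger(z_cxz_d).$$
Define $\mathbf J,\mathbf Q$ on $Y$ by
$$\mathbf J(e_{ij}\otimes x)=e_{s_{3i},s_{3j+1}}\otimes JJ_{3i,3j+1}x,\qquad (\mathbf Qy)_{kl}=J_{3k,3l+1}^\dagger Q\,y_{s_{3k},s_{3l+1}} .$$
These maps are compositions of amplifications of $\iota,\iota^\dagger,J,Q$, multiplications by diagonal unitaries, and row and column inclusions or restrictions. Hence they are contractions. Also $\mathbf Q\mathbf J=\mathrm{Id}$.

From now on, $\alpha=(a,b,c,d)=(3i,3j+1,3k,3l+1)$. The entry of $S=\mathbf QT\mathbf J$ from position $(i,j)$ to position $(k,l)$ is $J_{cd}^\dagger QT_{s(\alpha)}JJ_{ab}$.

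With $m=\max\alpha$, either $E_{m-1}J_{ab}=0$ or $J_{cd}^\dagger E_{m-1}=0$. Since $G'$ commutes with $E_{m-1}$, (4) shows that this entry is within $3\sum_{n\ge m}\delta_n$ of $J_{cd}^\dagger G^\alpha J_{ab}$. At most $m^4$ tuples have maximum $m$. So the sum of all these errors is at most $3\Delta$.

**Step 3: summing by levels.** Let $\mathcal D_n$ be the operator matrix with entries $J_{cd}^\dagger D_n^\alpha J_{ab}$. If $a\ne c$ and $\max(a,c)>n$, the entry is zero, because a single $z$ is traced out in position $\max(a,c)$. The same applies to $b,d$. If $a=c>n$, the two factors $z_a$ cancel, and likewise if $b=d>n$.

Thus each entry depends only on the $n$-type of $\alpha$, and only the following types contribute:

- $a,b,c,d\le n$;
- $a,c\le n<b=d$;
- $b,d\le n<a=c$;
- $a=c>n$ and $b=d>n$, with either $a<b$ or $a>b$.

There are at most $n^4+2n^2+2$ such types. For $n\ge1$, each contributes an amplified operator of norm at most $2\delta_n$, composed with a matrix operation. In the first three cases this operation moves one entry, a tail of one row, or a tail of one column, so it is contractive. In the last case it is a corner compression followed by $P_+$ or $P_-$.

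For $n=0$ we get $\mathcal D_0=\xi_+P_++\xi_-P_-$ with scalars $\xi_\pm$.

**Step 4: the case $1<p<\infty$.** By (Q2) and Steps 2 and 3,
$$\|S-\xi_+P_+-\xi_-P_-\|\le C_p\Delta .$$
We now move $Y$ into its upper triangular part, as in [AL]. Full transposition $y\mapsto y^{\mathsf T}$, on the matrix indices and on all tensor factors, is an isometry of $Y$. Define isometries of $\ell_2$ by $w_0e_i=e_{2i}$ and $w_1e_i=e_{2i-1}$, and put
$$U_0y=w_0(P_+y)w_0^*+w_1(P_-y)^{\mathsf T}w_1^*,\qquad V_0y=w_0^*yw_0+(w_1^*yw_1)^{\mathsf T}.$$
Then $V_0U_0=\mathrm{Id}$ and $P_+U_0=U_0$, and both norms depend only on $p$. Take $U=\mathbf JU_0$, $V=V_0\mathbf Q$ and $\xi=\xi_+$.

**Step 5: the case $p=1$.** For $x,y\in A$, the matrix $(\langle T_{(i,j,i,j)}x,y\rangle)_{ij}$ is a Schur multiplier of the trace class, of norm at most $\|T\|\|x\|_\infty\|y\|_\infty$. To see this, average the operator
$$h\mapsto(\mathrm{Id}\otimes\langle\cdot,y\rangle)T(h\otimes x)$$
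over conjugation by independent sign changes of rows and columns.

Convex combinations and pointwise limits preserve this bound. So $\big(\kappa(T_{(i,j,i,j)})_n(x,y)\big)_{ij}$ is a bounded Schur multiplier for $x,y\in A_n$. By (Q3), its two iterated limits along $\mathcal U$ agree: both equal the inner product of the weak limits of $(f_i)$ and $(g_j)$.

Consequently the two types in the last case of Step 3 have the same systems, at every level. Their triangular projections add up to a corner compression, which is contractive, and $\xi_+=\xi_-$. Hence $\|\mathcal D_n\|\le10n^4\delta_n$ for $n\ge1$, and $\|S-\xi_+\mathrm{Id}\|\le13\Delta$. Take $U=\mathbf J$ and $V=\mathbf Q$. ∎

## 6. Proof of Theorem A(3)

Here we may only use unitaries that preserve a given state. The limiting averages become measures on the circle $\mathbb T$.

### 6.1. Setting

In this section $A_I=\bigotimes_{i\in I}M_4$, and $\phi$ is the product state with one-site density
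$$\rho=\mathrm{diag}(1,1,\lambda,\lambda)/(2+2\lambda).$$
The associated factor is $R_\lambda\bar\otimes R\cong R_\lambda$. Write $\rho_I$ for the density of $\phi$ on $A_I$.

Let $X_I$ be $A_I$ with the unnormalized trace norm, and put $X_n=X_{[1,n]}$. The predual $X$ is the completion of $\bigcup X_n$ under the inclusions $x\mapsto x\otimes\rho$. The pairing is $\langle x,y\rangle=\mathrm{Tr}(y^*x)$, and $E_n$ is the partial trace onto $X_n$. The vector $1\in X_0$ represents $\phi$.

Give the four basis vectors of $\mathbb C^4$ the *heights* $0,0,1,1$. A word $a\in\{1,2,3,4\}^I$ has height $|a|$, the sum of the heights of its letters, and weight $r_a=\phi(e_{aa})$. The matrix unit $e_{ab}$ has *degree* $|a|-|b|$. The formula
$$\sigma_te_{ab}=e^{it(|a|-|b|)}e_{ab}$$
defines a strongly continuous isometric action of $\mathbb T$ on $X$.

Let $|I|=m$, and let $p_s\in A_I$ be the projection onto the span of the words of height $s$, for $0\le s\le m$. Its rank is at least $2^m$. A unitary in $A_I$ is *admissible* if it commutes with every $p_s$. Conjugation by such a unitary is isometric on $X$, fixes $\rho_I$, and commutes with $\sigma_t$. The admissible unitaries form a group to which (Q1) applies.

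The distribution $P_m(s)=\phi(p_s)$ is binomial with parameter $\theta=\lambda/(1+\lambda)$. Call $s$ *typical* if $|s-\theta m|\le m^{2/3}$. As $m\to\infty$, the atypical values have total mass $o(1)$, and $\max_sP_m(s)\to0$. Moreover, for fixed integers $i,j$,
$$P_{m+i}(s+j)/P_m(s)\to1\quad\text{uniformly for typical }s.\tag{5}$$

If $c$ lies in a single tensor factor of $A_I$ and $u$ is a random admissible unitary, then
$$c^\natural:=\mathbb E\,ucu^*=\sum_s\zeta_c(s)p_s,\qquad \zeta_c(s)=\frac{\phi(cp_s)}{P_m(s)}=\sum_{i=1}^4r_ic_{ii}\frac{P_{m-1}(s-|i|)}{P_m(s)} .$$
Therefore
$$|\zeta_c|\le\|c\|,\qquad \zeta_c(s)\to\phi(c)\quad\text{uniformly for typical }s.\tag{6}$$

### 6.2. Limiting measures

Let $I=(n,N]$. For words $a,b$ on $I$ and an operator $\Phi$ on $X$ or $X_N$, define $\Phi[a,b]$ on $X_n$ by
$$\langle\Phi[a,b]x,y\rangle=\langle\Phi(x\otimes e_{ab}),y\otimes e_{ab}\rangle .$$
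Then $\|\Phi[a,b]\|\le\|\Phi\|$. Put $\omega_I(\Phi)=\sum_{a,b}r_ar_b\Phi[a,b]$.

Write $L_{c,c'}h=chc'$. For $c,c'\in A_I$ and $K$ linear on $X_n$,
$$\omega_I(K\otimes L_{c,c'})=\phi(c)\phi(c')K.\tag{7}$$
These tensors span the operators on $X_N$. Hence $\omega_I(\Phi^u)=\omega_I(\Phi)$ for admissible $u\in A_I$.

For an operator $T$ on $X$ and $k\in\mathbb Z$, set
$$K_{n,k}^N=\sum_{|a|-|b|=k}\frac{r_ar_b}{\sqrt{P_{N-n}(|a|)P_{N-n}(|b|)}}\,T[a,b],\qquad K_{n,k}=\lim_{N\to\mathcal U}K_{n,k}^N .$$
The weights add up to $\sum_s\sqrt{P_{N-n}(s+k)P_{N-n}(s)}\le1$, so the limit exists.

**Lemma 4.** *There are unique measures $\mu_n=\mu_n(T)$ on $\mathbb T$, with values in the operators on $X_n$, such that*
$$K_{n,k}=\int e^{ikt}\sigma_t\,d\mu_n(t)\qquad(k\in\mathbb Z).$$
*They have the following properties.*

(a) *For $x\in X_n$, the measure $\mu_nx$ has total variation at most $\|T\|\|x\|$.*

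(b) *$\mu_n=\omega_{(n,M]}(\mu_M)$ for $n<M$.*

(c) *$\mu_M(T^u)=\mu_M(T)^u$ for admissible $u\in A_M$.*

*Proof.* Fix $N$ and write $P=P_{N-n}$. For each $s$, choose words $a_s,b_s$ of height $s$ and signs $\epsilon_s,\epsilon_s'$, all uniformly and independently. For an $A_n$-valued trigonometric polynomial $f=\sum f_ke^{ikt}$, put
$$h=\sum_{s,s'}\epsilon_s\epsilon'_{s'}\sqrt{P(s)P(s')}\,e_{a_sb_{s'}},\qquad y=\sum_{s,s'}\epsilon_s\epsilon'_{s'}f_{s-s'}\otimes e_{a_sb_{s'}} .$$
The matrix $h$ has rank one and trace norm one. Up to signs and relabelling, $y$ is a finite section of a block Toeplitz matrix, so $\|y\|\le\sup_t\|f(t)\|$. Consequently
$$\Big|\sum_k\langle K_{n,k}^Nx,f_k\rangle\Big|=\big|\mathbb E\langle T(x\otimes h),y\rangle\big|\le\|T\|\|x\|\sup_t\|f(t)\| .$$
Pass to the limit. The Riesz representation theorem gives a unique $X_n$-valued measure $\nu_x$, of variation at most $\|T\|\|x\|$, with $\int e^{ikt}d\nu_x=K_{n,k}x$ for all $k$. It is linear in $x$. Setting $d\mu_n(t)x=\sigma_{-t}\,d\nu_x(t)$ proves existence, uniqueness and (a).

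By uniqueness, (b) amounts to
$$K_{n,k}=\sum_{a,b}r_ar_b\,K_{M,k-|a|+|b|}[a,b],$$
where $a,b$ are words on $(n,M]$. Before the limit in $N$ is taken, both sides are weighted sums of the operators $T[aa',bb']$ with $|aa'|-|bb'|=k$. Each sum has total weight at most one. The respective weights are $r_{aa'}r_{bb'}$ divided by
$$\sqrt{P_{N-n}(|aa'|)P_{N-n}(|bb'|)}\qquad\text{and}\qquad\sqrt{P_{N-M}(|a'|)P_{N-M}(|b'|)} .$$
By (5), their ratio tends uniformly to one on the terms with $|bb'|$ typical. These terms carry weight $1-o(1)$ in the first sum, hence also in the second. This proves (b).

Part (c) follows from $T^u[a,b]=(T[a,b])^u$ for words on $(M,N]$. ∎

Define, as a strong operator integral,
$$\mathcal K_n(T)=\int\sigma_t\circ(d\mu_n(t)\otimes\mathrm{Id}).$$
Its norm is at most a constant depending on $n$ times the total variation of $\mu_n$. If $x\in X_n$ and $w\in X_{(n,N]}$ has degree $k$, then
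$$\mathcal K_n(T)(x\otimes w)=K_{n,k}x\otimes w .$$
Define $\mathcal M_n(T)$ by (1).

### 6.3. Stabilization

**Lemma 5.** *Fix $T$ and $n\ge1$. If $u$ is a random admissible unitary in $A_I$, where $I=[n,N]$, then*
$$\lim_{N\to\mathcal U}\mathbb E\,\|\mathcal M_n(T^u)-\mathcal M_{n-1}(T)\|=0 .$$

*Proof.* Assume $\|T\|\le1$, and write $m=|I|$ and $P=P_m$. We estimate the two terms of (2). Fix norm-one elements $x\in X_{n-1}$, $y\in A_{n-1}$ and $c,c'\in A_{\{n\}}$.

*The term $H$.* It suffices to treat the entries $\langle H(x\otimes c\rho),y\otimes c'\rangle$. They are $4$-Lipschitz in $u$, so by (Q1) we need only show that their means tend to zero. The algebra $A_{\{n\}}$ is spanned by $1$ and by homogeneous elements of $\ker\phi$. This leaves three cases.

If $c=c'=1$, the entry is zero.

If $c=1$ and $\phi(c')=0$, its mean is $\langle Tx,y\otimes c'^\natural\rangle$. By (6), the elements $c'^\natural$ are uniformly bounded and $\phi(|c'^\natural|^2)\to0$. By Cauchy–Schwarz, $\langle g,y\otimes c'^\natural\rangle\to0$ for each $g\in\bigcup X_l$. By density, the same holds for $g=Tx$.

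Finally, let $c$ have degree $k$ and $\phi(c)=0$. Define a contraction $\Theta$ on $X_I$ by $\langle\Theta w,v\rangle=\langle T(x\otimes w),y\otimes v\rangle$, and put $\bar\Theta=\mathbb E\,\Theta^u$. The mean of the entry is
$$\langle\bar\Theta(c\rho_I),c'\rangle-\phi(c'^*c)\langle K_{n-1,k}x,y\rangle .\tag{8}$$
Let $\eta_{s,s'}$ be the average of $\langle\Theta e_{ab},e_{ab}\rangle$ over $|a|=s$ and $|b|=s'$.

The blocks $p_sX_Ip_{s'}$ with $s\ne s'$, and the traceless parts of the blocks $p_sX_Ip_s$, are pairwise inequivalent nontrivial irreducible representations of the admissible group. The remaining summand, spanned by the $p_s$, is trivial. By Schur's lemma and comparison of traces, $\bar\Theta$ acts on these nontrivial summands by the scalars $\eta_{s,s'}$ and $\eta_{s,s}+O(4^{-m})$, respectively.

By (6), $\|c^\natural\rho_I\|_1\to0$. The matrix $(c-c^\natural)p_s\rho_I$ is traceless and lies in the block $(s+k,s)$. Hence
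$$\begin{aligned}
\langle\bar\Theta(c\rho_I),c'\rangle&=\sum_s\eta_{s+k,s}\,\phi(c'^*cp_s)+o(1)\\
&=\phi(c'^*c)\sum_s\eta_{s+k,s}\sqrt{P(s+k)P(s)}+o(1).
\end{aligned}$$
The second equality uses (5), and (6) for $c'^*c$. The last sum is exactly $\langle K_{n-1,k}^Nx,y\rangle$. So (8) tends to zero along $\mathcal U$.

*The second term.* It suffices to show that the expected total variation of
$$\Psi=\mu_n(T^u)-\mu_{n-1}(T)\otimes\mathrm{Id}$$
tends to zero. By (7) and the faithfulness of $\phi$, the functionals
$$\Phi\mapsto\langle\omega_{\{n\}}(L_{c,c'}\Phi)x,y\rangle$$
separate the operators on $X_n$. So it suffices to consider the image of $\Psi$ under one such functional.

For words $a,b$ on $I$, let
$$\nu_{ab}=(\langle\cdot,y\rangle\otimes\mathrm{Id})\,\mu_N(T)(x\otimes e_{ab}).$$
By Lemma 4(a), this $X_I$-valued measure has variation at most one. By Lemma 4(b), Lemma 4(c) and the invariance of $\omega_I$, the scalar measure to be estimated is
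$$\sum_{a,b}r_ar_b\,\big\langle ucu^*\,\nu_{ab}\,uc'u^*-\phi(c)\phi(c')\nu_{ab},\ e_{ab}\big\rangle .\tag{9}$$

Call $(a,b)$ *good* if $|a|$ and $|b|$ are typical and differ by at least $3$. The other pairs have total weight $o(1)$, so they contribute $o(1)$ to the variation of (9).

Let $(a,b)$ be good and let $\|h\|_1\le1$. The function
$$F(u)=\langle ucu^*\,h\,uc'u^*,e_{ab}\rangle$$
is $4$-Lipschitz. It involves only row $a$ of $ucu^*$ and column $b$ of $uc'u^*$. Since $c$ and $c'$ change heights by at most one, these depend only on the blocks $up_s$ with $|s-|a||\le1$ and $|s-|b||\le1$, respectively. They are therefore independent, and
$$\mathbb EF=\zeta_c(|a|)\,\zeta_{c'}(|b|)\,\langle h,e_{ab}\rangle .$$
By (Q1) and (6),
$$\mathbb E\,|F-\phi(c)\phi(c')\langle h,e_{ab}\rangle|=o(1),$$
uniformly in $h$ and in good pairs.

Apply this with $h=(d\nu_{ab}/d|\nu_{ab}|)(t)$. Integrate against $|\nu_{ab}|$, which does not depend on $u$, and sum with weights $r_ar_b$. By Fubini's theorem, the expected variation of (9) is $o(1)$. ∎

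*Proof of Theorem A(3).* Lemma 5 lets us stabilize finitely many operators at each step using admissible unitaries. The proof of Lemma 3 applies unchanged. As in Section 4, we obtain contractions $J,Q$ with $QJ=\mathrm{Id}$ such that $QTJ$ is within $\varepsilon/2$ of
$$\mathcal M_0(T)=E_0TE_0+\Big(\int\sigma_t\,d\mu_0(t)\Big)(\mathrm{Id}-E_0).$$
Here $\mu_0$ is a scalar measure.

Choose words $a_0,\dots,a_m$ of length $m$ with $|a_s|=s$, and put $h=m^{-1/2}\sum_{s=1}^me_{a_sa_0}$. This is a traceless rank-one partial isometry. Shifting the tensor factors by $m$, define contractions
$$J_0x=h\otimes x,\qquad Q_0(w\otimes x)=\mathrm{Tr}(h^*w)\,x .$$
Then $Q_0J_0=\mathrm{Id}$ and $E_0J_0=0$, and
$$Q_0\mathcal M_0(T)J_0=\int\Big(\frac1m\sum_{s=1}^me^{ist}\Big)\sigma_t\,d\mu_0(t).$$
By dominated convergence, this tends in operator norm to $\mu_0(\{0\})\,\mathrm{Id}$. For large $m$, take $U=JJ_0$, $V=Q_0Q$ and $\xi=\mu_0(\{0\})$. ∎

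## 7. Proof of Theorem B

By (Q5), it suffices to treat the spaces $Z$ of Theorem A.

**Factorization.** Apply Theorem A with $\varepsilon=1/4$. One of $|\xi|$ and $|1-\xi|$ is at least $1/2$. Accordingly, $VTU$ or $V(\mathrm{Id}-T)U$ has an inverse of norm at most $4$. This proves the UPFP.

**The maximal ideal.** This is the argument of Dosev and Johnson [DJ]; see also [AK]. Let $\mathcal I$ be the set of operators through which the identity does not factor. It contains every proper ideal and is stable under left and right multiplication. If $V(S+T)U=\mathrm{Id}$, then the identity factors through $VSU$ or through $\mathrm{Id}-VSU=VTU$. Thus $\mathcal I$ is closed under addition, and it is the unique maximal ideal.

**Primariness.** Let $W=c_0(Z)$ if $Z=\mathcal A$, and $W=\ell_p(Z)$ otherwise, with $p=1$ for the preduals. We claim that $Z$ contains a complemented copy of $W$.

For the infinite factors $M$, use the diagonal in $M\cong B(\ell_2)\bar\otimes M$.

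For $L_p(R)$ and $\mathcal A$, use the orthogonal projections $q_k=e_{11}^{\otimes(k-1)}\otimes e_{22}$. Each corner $q_kZq_k$ is isometric to $Z$, and together they span a copy of $W$. On $L_p(R)$, the map $x\mapsto\sum q_kxq_k$ is a contractive projection onto this copy.

On $\mathcal A$, let $\psi$ be the product of the states $b\mapsto b_{11}$. It vanishes on each $q_k\mathcal Aq_k$, and $q_kxq_k=\psi(x)q_k$ for $x\in A_n$ and $k>n$. Hence
$$x\mapsto\sum_kq_k\big(x-\psi(x)1\big)q_k$$
is a projection of cb norm at most $2$ onto a completely isometric copy of $c_0(\mathcal A)$. This proves the claim.

By (Q4), every complemented subspace of $Z$ that contains a complemented copy of $Z$ is isomorphic to $W$. In particular, $Z\simeq W$.

Now let $P$ be a projection on $Z$. After replacing $P$ by $\mathrm{Id}-P$ if necessary, there are operators $U,V$ with $VPU=\mathrm{Id}$. Then $PUV$ restricts to a projection of $PZ$ onto $PUZ\simeq Z$. Hence $PZ\simeq Z$.

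If $Z=\mathcal A$ and $P$ is completely bounded, the cb statement of Theorem A makes every map in this argument completely bounded. So the range of $P$ or of $\mathrm{Id}-P$ is completely isomorphic to $\mathcal A$. ∎

## References

[AA] A. Acuaviva, P. Acuaviva, *Mathematical discovery in the wild: AI-guided proofs in Banach space theory*, arXiv:2607.17388.

[AK] A. Acuaviva, T. Kania, *Primariness and the primary factorisation property*, arXiv:2605.21711.

[AL] J. Arazy, J. Lindenstrauss, *Some linear topological properties of the spaces $C_p$ of operators on Hilbert space*, Compositio Math. 30 (1975).

[Ar] J. Arazy, *On large subspaces of the Schatten $p$-classes*, Compositio Math. 41 (1980); *A remark on complemented subspaces of unitary matrix spaces*, Proc. Amer. Math. Soc. 79 (1980).

[As] A. Arias, *Nest algebras in $c_1$*, arXiv:math/9402209.

[B] G. Blower, *The Banach space $B(\ell^2)$ is primary*, Bull. London Math. Soc. 22 (1990).

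[DJ] D. Dosev, W. B. Johnson, *Commutators on $\ell_\infty$*, Bull. London Math. Soc. 42 (2010).

[GK] I. Gohberg, M. Krein, *Theory and Applications of Volterra Operators in Hilbert Space*, Amer. Math. Soc., 1970.

[GM] M. Gromov, V. Milman, *A topological application of the isoperimetric inequality*, Amer. J. Math. 105 (1983).

[HRS] U. Haagerup, H. Rosenthal, F. Sukochev, *Banach embedding properties of non-commutative $L^p$-spaces*, Mem. Amer. Math. Soc. 163 (2003); arXiv:math/0005150, whose numbering we use.

[HS] J. Huang, F. Sukochev, *$L_p$-spaces, $0<p\ne2<\infty$, associated with type III and semifinite von Neumann algebras are not isomorphic*, arXiv:2610.11055.

[K] E. Kirchberg, *On subalgebras of the CAR-algebra*, J. Funct. Anal. 129 (1995).

[L] J. Lindenstrauss, *Decomposition of Banach spaces*, Indiana Univ. Math. J. 20 (1971).

[LMMS] R. Lechner, P. Motakis, P. F. X. Müller, Th. Schlumprecht, *The space $L_1(L_p)$ is primary for $1<p<\infty$*, arXiv:2102.10088.

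[LP] J. Lindenstrauss, A. Pełczyński, *Contributions to the theory of the classical Banach spaces*, J. Funct. Anal. 8 (1971).

[Ma] B. Maurey, *Sous-espaces complémentés de $L^p$, d'après P. Enflo*, Séminaire Maurey–Schwartz 1974–1975.

[MM] E. Meckes, M. Meckes, *Spectral measures of powers of random matrices*, Electron. Commun. Probab. 18 (2013).

[Pe] A. Pełczyński, *Projections in certain Banach spaces*, Studia Math. 19 (1960).

[Pi] G. Pisier, *Similarity Problems and Completely Bounded Maps*, 2nd ed., Lecture Notes in Math. 1618, Springer, 2001.

[Po] S. Popa, *On a problem of R. V. Kadison on maximal abelian \*-subalgebras in factors*, Invent. Math. 65 (1981).
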